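\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\def\R{\mathbb{R}}
\def\e{\varepsilon}
\def\LL{\mathcal{L}}
\def\EE{\mathcal{E}}
\def\SS{\mathcal{S}}
\def\X{\mathbb{X}}
\DeclareMathOperator*{\essinf}{ess\,inf}
\DeclareMathOperator{\dist}{dist}

\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}[definition]{Remark}
\theoremstyle{plain}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{lemma}[definition]{Lemma}
\numberwithin{equation}{section}

\begin{document}

\title[Uniqueness with measure data]{Uniqueness for local, nonlocal and mixed $p$-Laplace equations with measure data}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Dirichlet problem $\LL u=\mu$ has exactly one solution for every finite nonnegative measure $\mu$, when $\LL$ is the $p$-Laplacian, the fractional $p$-Laplacian or their sum. The measure may charge sets of zero capacity. For the $p$-Laplacian we deduce that renormalized solutions are unique for every finite signed measure. We also prove a Brezis--Oswald theorem for $\LL u=f(x,u)+\mu$, with a necessary and sufficient condition for existence.
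\end{abstract}
\maketitle

\section{Introduction}

This paper deals with uniqueness for equations driven by
\[
\LL u:=-\alpha\Delta_pu+\beta(-\Delta)^s_pu+c|u|^{p-2}u,
\]
where $p\in(1,\infty)$, $s\in(0,1)$, $\alpha,\beta,c\ge0$, $\alpha+\beta>0$, and
\[
(-\Delta)_p^su(x):=2\,\mathrm{P.V.}\int_{\R^n}\frac{|u(x)-u(y)|^{p-2}(u(x)-u(y))}{|x-y|^{n+ps}}\,dy .
\]
If $\alpha=0$ we assume $sp<n$. Throughout, $\Omega\subset\R^n$, $n\ge2$, is a bounded connected open set, with no regularity of the boundary.

Brezis and Oswald \cite{BO} showed that $-\Delta u=f(x,u)$ has at most one positive solution when $f(x,t)/t$ is decreasing, and they characterized existence by two eigenvalue conditions. D\'iaz and Sa\'a \cite{DS} treated the $p$-Laplacian. Biagi, Mugnai and Vecchi \cite{BMV,BMV2} treated the mixed operator $\LL_{p,s}=-\Delta_p+(-\Delta)^s_p$. These uniqueness proofs test the equation with quotients of two solutions, and they concern solutions of finite energy. Our purpose is to carry the quotient method to solutions of infinite energy. There, uniqueness is a problem already for
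\begin{equation}\label{P}
\begin{cases}
\LL u=\mu&\text{in }\Omega,\\
u=0&\text{in }\R^n\setminus\Omega,
\end{cases}
\end{equation}
where $\mu$ is a finite measure on $\Omega$.

For $\LL=-\Delta_p$, solutions of \eqref{P} were constructed in \cite{BG,KM}. Serrin's example \cite{Se} shows that distributional solutions form too large a class, even for linear equations with bounded coefficients. The accepted notion is the \emph{renormalized solution} of Dal Maso, Murat, Orsina and Prignet \cite{DMOP}; for $\mu\geq0$ it agrees locally with that of a $p$-superharmonic solution \cite{KKT}. Uniqueness results are available
\begin{itemize}
\item for $p=2$, by duality \cite{St}, and for $p=n$ \cite{GIS,DHM} (the case $p>n$ is variational);
\item for $L^1$ data \cite{B6}, and for measures which vanish on sets of zero capacity \cite{BGO,KX};
\item for a Dirac mass \cite{KV};
\item for two solutions known in advance to be close, for instance with bounded difference \cite{DMOP}.
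\end{itemize}
Uniqueness for a general measure was left open in \cite{DMOP}. We know of no earlier proof, even for $\mu\ge0$. For the fractional and the mixed operators, solutions were obtained as limits of approximations in \cite{KMS} and \cite{BS}, and the same question arises: does the limit depend on the approximation?

Our main result answers this for all three operators. Solutions are understood as in Definition \ref{def} below, which covers renormalized solutions and limits of approximations with nonnegative data. \emph{Narrow} convergence of measures means convergence against bounded continuous functions on $\Omega$.

\begin{theorem}\label{A}
For every finite measure $\mu\ge0$ on $\Omega$, problem \eqref{P} has exactly one solution $\SS(\mu)$. Moreover:
\begin{itemize}
\item[(1)] if $\mu\le\mu'$, then $\SS(\mu)\le\SS(\mu')$ a.e.;
\item[(2)] if $0\le\mu_j\to\mu$ narrowly, then $\SS(\mu_j)^{p-1}\to\SS(\mu)^{p-1}$ in $L^1(\Omega)$.
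\end{itemize}
\end{theorem}

In the local case the sign condition can be removed.

\begin{theorem}\label{B}
Let $1<p\le n$. For every finite signed measure $\mu$ on $\Omega$, the problem $-\Delta_pu=\mu$ in $\Omega$, $u=0$ on $\partial\Omega$, has exactly one renormalized solution.
\end{theorem}

We then return to the Brezis--Oswald problem, now with a measure:
\begin{equation}\label{PBO}
\begin{cases}
\LL u=f(x,u)+\mu&\text{in }\Omega,\\
u\ge0&\text{in }\Omega,\\
u=0&\text{in }\R^n\setminus\Omega.
\end{cases}
\end{equation}
A solution is a function $u$ with $f(\cdot,u)\in L^1(\Omega)$ and $u=\SS(f(\cdot,u)+\mu)$. We assume:
\begin{itemize}
\item[(f1)] $f:\Omega\times[0,\infty)\to[0,\infty)$ is a Carath\'eodory function;
\item[(f2)] $f(x,t)\le\Lambda(1+t^{p-1})$ for some $\Lambda>0$;
\item[(f3)] $f(x,t)/t^{p-1}$ is strictly decreasing in $t>0$, for a.e.\ $x$.
\end{itemize}
The sign-changing nonlinearities of \cite{BMV} are brought to this form by adding a multiple of $u^{p-1}$ to both sides. This is why $\LL$ contains the constant $c$. We set $a_\infty(x):=\lim_{t\to\infty}f(x,t)/t^{p-1}$ and
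\[
\lambda_1(\LL-a_\infty):=\inf\Big\{\EE(\varphi)-\int_\Omega a_\infty|\varphi|^p\,dx:\ \varphi\in\X,\ \|\varphi\|_{L^p}=1\Big\},
\]
where $\EE$ is the energy of $\LL$ and $\X$ is the energy space, see Section \ref{S2}.

\begin{theorem}\label{C}
Assume \emph{(f1)--(f3)}, and let $0\le\mu\le\mu'$ be finite measures.
\begin{itemize}
\item[(1)] If $u$ and $v\not\equiv0$ solve \eqref{PBO} with data $\mu$ and $\mu'$, then $u\le v$. In particular, \eqref{PBO} has at most one nontrivial solution.
\item[(2)] If $\mu\ne0$, then \eqref{PBO} has a solution if and only if $\lambda_1(\LL-a_\infty)>0$.
\end{itemize}
\end{theorem}

For sublinear equations in $\R^n$ driven by the $p$-Laplacian, uniqueness was proved by Phuc and Verbitsky \cite{PV} when the measures do not charge sets of zero capacity.

We briefly describe the proof of Theorem \ref{A}. Given two solutions $u,v$, we want to test the equations with a bounded function $\phi$ of the quotient $u/(v+\eta)$, where $\eta>0$. This is not allowed a priori, since $\phi$ has no defined value on the set $\{u=v=\infty\}$, which carries the singular part of $\mu$. Two observations remove the obstacle.

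First, scaling alone bounds the energy of $\phi$ on $\{u+v>N\}$ by $O(N^{1-p})$. An inequality of Picone type improves this to $o(N^{1-p})$.

Second, every bounded function of finite energy with this improved decay is an admissible test function. To see this we average it over balls whose radius is comparable to the distance from $\{u+v\le N\}$. The errors form a geometric series, because the weak Harnack inequality holds with an exponent larger than $p-1$.

Mollifiers with variable radius are classical \cite{Bu}. Modifying a test function on an exceptional open set is the idea behind Lipschitz truncation, as used for very weak solutions by Lewis \cite{Le}. The homogeneity of $\LL$ is essential in our argument, so general Leray--Lions operators are not covered. We also do not treat signed measures when $\beta>0$.

The paper is organized as follows. Section \ref{S2} contains the notation and the basic estimates. Section \ref{S3} is devoted to admissible test functions. Theorems \ref{A}, \ref{B} and \ref{C} are proved in Sections \ref{S4}, \ref{S5} and \ref{S6}.

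\section{Notation and preliminary results}\label{S2}

We write $J(\xi):=|\xi|^{p-2}\xi$ for scalars and vectors, $p':=p/(p-1)$, and $T_k(t):=\max\{-k,\min\{t,k\}\}$. By homogeneity and compactness, for every $\lambda>0$ there is $c_\lambda>0$ such that
\begin{equation}\label{mon}
(J\xi-J\xi')\cdot(\xi-\xi')\ge c_\lambda|\xi-\xi'|^p\quad\text{if }|\xi-\xi'|\ge\lambda(|\xi|+|\xi'|).
\end{equation}

It is convenient to treat the three terms of $\LL$ together. We add to $\R^n$ a point $*$, regarded as a point outside $\Omega$. Thus functions which vanish outside $\Omega$ also vanish at $*$. Let $Z$ be the disjoint union of $\R^n$ and of the set of \emph{pairs} $\R^n\times(\R^n\cup\{*\})$. Let $\nu$ be the measure on $Z$ equal to $\alpha\,dx$ on $\R^n$, and to
\[
\beta|x-y|^{-n-ps}\,dx\,dy+c\,dx\,\delta_*(dy)
\]
on pairs. We set $D\phi:=\nabla\phi$ on $\R^n$ and $D\phi(x,y):=\phi(x)-\phi(y)$ on pairs. Then
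\[
\langle\LL a,\phi\rangle=\int_ZJ(Da)\cdot D\phi\,d\nu,\qquad
\EE(\phi):=\int_Z|D\phi|^p\,d\nu=\int_{\R^n}g_\phi^p\,dx,
\]
where
\[
g_\phi(x)^p:=\alpha|\nabla\phi(x)|^p+\beta\int_{\R^n}\frac{|\phi(x)-\phi(y)|^p}{|x-y|^{n+ps}}\,dy+c|\phi(x)|^p.
\]
If $\phi$ is Lipschitz with compact support, then $g_\phi$ is bounded. For $w\ge0$ we define $\hat w$ on $Z$ by $\hat w(x):=w(x)$ and $\hat w(x,y):=\max\{w(x),w(y)\}$. Then
\begin{equation}\label{hat}
\int_{\{w>k\}}g_\phi^p\,dx\le\int_{\{\hat w>k\}}|D\phi|^p\,d\nu\le2\int_{\{w>k\}}g_\phi^p\,dx.
\end{equation}

Let $\X$ be the completion of $C_c^\infty(\Omega)$ in the norm $\EE^{1/p}$. Its elements are extended by zero outside $\Omega$. We use the following standard facts. The space $\X$ is reflexive and compactly embedded in $L^p(\Omega)$, and for some $\kappa>1$
\begin{equation}\label{sob}
\|\phi\|_{L^{\kappa p}}^p\le C\,\EE(\phi)\qquad(\phi\in\X).
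\end{equation}
If $H$ is Lipschitz, $H(0,0)=0$ and $a,b\in\X$, then $H(a,b)\in\X$. Every $\phi\in\X$ with $0\le\phi\le1$ is a limit in $\X$ of functions in $C_c^\infty(\Omega)$ with the same bounds. Finally, the local and discrete Picone inequalities \cite{AH,BF} state that
\begin{equation}\label{pic}
J(Da)\cdot D\big(b^p/a^{p-1}\big)\le|Db|^p\qquad(a>0,\ b\ge0).
\end{equation}

A \emph{supersolution} is a function $a\in\X$ such that $\langle\LL a,\phi\rangle\ge0$ for all $0\le\phi\in\X$. In this case $\LL a$ is a nonnegative Radon measure on $\Omega$. By approximation,
\begin{equation}\label{mass}
\langle\LL a,(1-\zeta)\phi\rangle\le\int_\Omega(1-\zeta)\,d(\LL a)
\end{equation}
whenever $\zeta\in C_c^\infty(\Omega)$ and $\phi\in\X$ take values in $[0,1]$. The choice $\zeta=0$ is allowed.

The only regularity result we need is the weak Harnack inequality.

\begin{theorem}[\cite{Tr,DKP,GK}]\label{WH}
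There is $\gamma>p-1$ with the following property. For every compact $K\subset\Omega$ there are $r_0,C>0$ such that every bounded supersolution $a\ge0$ satisfies
\begin{equation}\label{wh}
\Big(\frac1{|B_r|}\int_{B_r(x)}a^\gamma\,dy\Big)^{1/\gamma}\le C\essinf_{B_r(x)}a\qquad(x\in K,\ 0<r\le r_0).
\end{equation}
\end{theorem}

The case $\beta=0$ is in \cite{Tr}, where lower order terms are allowed. The case $\alpha=0$ is in \cite{DKP}, and the mixed case is in \cite{GK}. The tail terms in these two papers vanish, since $a\ge0$ in $\R^n$. Both papers take $c=0$, but allow any symmetric kernel comparable to $|x-y|^{-n-ps}$. To include $c>0$, fix a ball $B$ disjoint from $\overline\Omega$ and add the constant $c/(2|B|)$ to the kernel on $(\Omega\times B)\cup(B\times\Omega)$. On $\X$ this produces exactly the term $cJ(a)$.

By H\"older's inequality we may assume $\gamma\le\kappa(p-1)$. Since $\Omega$ is connected, \eqref{wh} shows that $a$ either vanishes identically or has a positive lower bound on each compact subset of $\Omega$.

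\begin{lemma}\label{trunc}
If $a\ge0$ is a supersolution, then so is $T_ka$, and $(\LL T_ka)(\Omega)\le(\LL a)(\Omega)$.
\end{lemma}

\begin{proof}
Let $0\le\phi\in\X$ and $b:=T_ka+\phi$. By convexity of $|\cdot|^p$,
\[
\EE(\min\{a,b\})+\EE(\max\{a,b\})\le\EE(a)+\EE(b).
\]
Also $\EE(\max\{a,b\})\ge\EE(a)$, because $a$ is a supersolution. Hence
\[
\EE(b)\ge\EE(\min\{a,b\})\ge\EE(T_k\min\{a,b\})=\EE(T_ka).
\]
Replacing $\phi$ by $t\phi$ and letting $t\downarrow0$, we see that $T_ka$ is a supersolution.

Now let $a\not\equiv0$, and let $\zeta\in C_c^\infty(\Omega)$ with $0\le\zeta\le1$. For small $t>0$ we have $\zeta\le T_ta/t$. Since $J(DT_ka)\cdot DT_ta\le J(Da)\cdot DT_ta$, \eqref{mass} gives
\[
\langle\LL T_ka,\zeta\rangle\le t^{-1}\langle\LL T_ka,T_ta\rangle\le t^{-1}\langle\LL a,T_ta\rangle\le(\LL a)(\Omega).\qedhere
\]
\end{proof}

\begin{definition}\label{def}
Let $\mu\ge0$ be a finite measure on $\Omega$. A measurable function $u:\R^n\to[0,\infty)$ is a \emph{solution} of \eqref{P} if
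\begin{enumerate}
\item $T_ku$ belongs to $\X$ and is a supersolution, for every $k>0$;
\item $\LL T_ku\to\mu$ narrowly as $k\to\infty$.
\end{enumerate}
\end{definition}

As usual, when $\alpha>0$ the gradient of $u$ is defined by $\nabla u:=\nabla T_ku$ on $\{u<k\}$.

\begin{remark}\label{rem}
(1) By Lemma \ref{trunc}, $(\LL T_ku)(\Omega)$ is nondecreasing in $k$. So condition (2) is equivalent to convergence in distributions together with the bound $(\LL T_ku)(\Omega)\le\mu(\Omega)$ for all $k$. This bound excludes sources on $\partial\Omega$, such as the centre of a punctured ball.

(2) If $0\le h\in L^{p'}(\Omega)$, the weak solution $a\in\X$ of $\LL a=h$ is a solution in the sense of Definition \ref{def}. This follows from Lemma \ref{trunc} and from $T_ka\to a$ in $\X$. If $h$ is bounded, then $a$ is bounded, by \eqref{sob} and Stampacchia's truncation argument.

(3) Renormalized solutions with nonnegative data satisfy Definition \ref{def}, see Section \ref{S5}.
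\end{remark}

\begin{lemma}\label{est}
Let $u$ solve \eqref{P}. With $C$ depending on $\mu$ only through an upper bound for $\mu(\Omega)$, we have
\begin{equation}\label{en}
\EE(T_ku)\le k\mu(\Omega),\qquad|\{u\ge k\}|\le Ck^{-\kappa(p-1)}.
\end{equation}
Moreover, for every Lipschitz function $\phi$ with compact support in $\Omega$,
\begin{equation}\label{dy}
\Big|\int_\Omega\phi\,d\mu-\langle\LL T_Nu,\phi\rangle\Big|\le C\sum_{i=0}^\infty(2^iN)^{1/p'}\|g_\phi\|_{L^p(\{u>2^iN\})}.
\end{equation}
\end{lemma}

\begin{proof}
The bounds \eqref{en} follow from \eqref{mass}, Remark \ref{rem}(1) and \eqref{sob}. We have $DT_{2k}u=DT_ku$ a.e.\ on $\{\hat u\le k\}$. So H\"older's inequality, \eqref{en} and \eqref{hat} give
\[
|\langle\LL T_{2k}u-\LL T_ku,\phi\rangle|\le Ck^{1/p'}\|g_\phi\|_{L^p(\{u>k\})}.
\]
Summing over $k=2^iN$ we obtain \eqref{dy}.
\end{proof}

The next statement is standard in the local case. The argument for the gradients is that of Boccardo and Murat \cite{BM}.

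\begin{proposition}\label{stab}
Let $u_j$ solve \eqref{P} with data $\mu_j\geq0$, where $\sup_j\mu_j(\Omega)<\infty$. Then, along a subsequence, $u_j\to u$ a.e.\ and $u_j^{p-1}\to u^{p-1}$ in $L^1(\Omega)$. If $\mu_j\to\mu$ narrowly, then $u$ solves \eqref{P} with datum $\mu$.
\end{proposition}

\begin{proof}
The first claim follows from \eqref{en}, the compact embedding and a diagonal argument. Note that $u_j^{p-1}$ is uniformly integrable because $\kappa>1$.

Fix $k$, and set $a_j:=T_ku_j$, $a:=T_ku$. Then $a_j\rightharpoonup a$ and $T_\delta(a_j-a)\rightharpoonup0$ in $\X$, for every $\delta>0$. By \eqref{mass},
\[
\limsup_{j\to\infty}\int_Z\big(J(Da_j)-J(Da)\big)\cdot DT_\delta(a_j-a)\,d\nu\le\delta\sup_j\mu_j(\Omega).
\]
The integrand is nonnegative, $|\{|a_j-a|\ge\delta\}|\to0$, and $\delta$ is arbitrary. Hence $\nabla a_j\to\nabla a$ in measure if $\alpha>0$. On pairs, $Da_j\to Da$ a.e. Therefore $J(Da_j)\rightharpoonup J(Da)$ in $L^{p'}(\nu)$. So $T_ku$ is a supersolution, and its mass is at most $\lim_j\mu_j(\Omega)=\mu(\Omega)$.

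For $\zeta\in C_c^\infty(\Omega)$, \eqref{dy} and \eqref{en} give
\[
\Big|\int_\Omega\zeta\,d\mu_j-\langle\LL T_ku_j,\zeta\rangle\Big|\le C_\zeta\,k^{-(\kappa-1)/p'}.
\]
We let $j\to\infty$, then $k\to\infty$, and conclude by Remark \ref{rem}(1).
\end{proof}

\section{Admissible test functions}\label{S3}

In this section and in the next one, $u$ and $v$ solve \eqref{P} with data $0\le\mu\le\mu'$, and
\[
w:=u+v.
\]
The following result compares the two equations on test functions which need not be defined $\mu$-almost everywhere.

\begin{proposition}\label{key}
Let $\phi\in\X$ satisfy $0\le\phi\le1$ and
\begin{equation}\label{small}
\lim_{N\to\infty}N^{p-1}\int_{\{w>N\}}g_\phi^p\,dx=0.
\end{equation}
Then $\displaystyle\limsup_{N\to\infty}\,\langle\LL T_Nu-\LL T_Nv,\phi\rangle\le0$.
\end{proposition}

\begin{proof}
\emph{Step 1: reduction to compact support.} Let $\zeta\in C_c^\infty(\Omega)$, $0\le\zeta\le1$. Since $g_{\zeta\phi}\le g_\phi+g_\zeta$ and $N^{p-1}|\{w>N\}|\to0$, the function $\zeta\phi$ also satisfies \eqref{small}. By \eqref{mass} and narrow convergence,
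\[
\limsup_{N\to\infty}\,\langle\LL T_Nu-\LL T_Nv,(1-\zeta)\phi\rangle\le\int_\Omega(1-\zeta)\,d\mu,
\]
and the right-hand side can be made arbitrarily small. So we may assume that $\phi$ vanishes outside a compact set $K\subset\Omega$.

Fix a compact neighbourhood $K'\subset\Omega$ of $K$. Then $g_\phi$ is bounded outside $K'$. Applying \eqref{wh} to $T_ku$ and $T_kv$, letting $k\to\infty$ and adding, we see that \eqref{wh} holds for $w$, with centres in $K'$ and radii $r\le r_0$. Below, $C$ does not depend on $N$, $k$ or $\e$.

\smallskip
\emph{Step 2: averaging.} Let $F$ be the support of the measure $\mathbf 1_{\{w\le N\}}dx$ in $\R^n$. It is closed and contains almost every point of $\{w\le N\}$. For $\e>0$ set
\[
\delta(x):=\tfrac14\dist(x,F)+\e,\qquad\phi_\e(x):=\frac1{|B_{\delta(x)}|}\int_{B_{\delta(x)}(x)}\phi\,dy.
\]
The ball of centre $x$ and radius $\dist(x,F)$ lies in $\{w>N\}$ up to a null set. Hence $\sup_x\dist(x,F)\to0$ as $N\to\infty$. We take $N\geq1$ large and $\e$ small. Then $5\delta\le r_0$ everywhere, and $\phi_\e$ is a nonnegative Lipschitz function with compact support in $\Omega$.

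For $|z|<1$, the map $S_z(x):=x+\delta(x)z$ is a bijection of $\R^n$ with
\[
\tfrac34|x-y|\le|S_zx-S_zy|\le\tfrac54|x-y|.
\]
The chain rule and the change of variable $y\mapsto S_zy$ give $g_{\phi\circ S_z}\le C\,g_\phi\circ S_z$ a.e. Since $\phi_\e$ is the mean of $\phi\circ S_z$ over $z\in B_1$, Jensen's inequality yields
\begin{equation}\label{ptw}
g_{\phi_\e}(x)^p\le\frac C{|B_{\delta(x)}|}\int_{B_{\delta(x)}(x)}g_\phi^p\,dy\qquad\text{for a.e.\ }x.
\end{equation}

\emph{Step 3: decay on the high level sets.} Let $k\ge N$. By \eqref{ptw} and Fubini's theorem,
\[
\int_{\{w>k\}}g_{\phi_\e}^p\,dx\le C\int_{\R^n}g_\phi^p\,\omega\,dy,\qquad
\omega(y):=\int_{\{w>k\}}\frac{\mathbf 1_{\{|x-y|<\delta(x)\}}}{|B_{\delta(x)}|}\,dx.
\]
If $|x-y|<\delta(x)$, then $\frac45\delta(y)\le\delta(x)\le\frac43\delta(y)$. Therefore
\begin{equation}\label{om}
\omega(y)\le C\,\frac{|\{w>k\}\cap B_{5\delta(y)}(y)|}{|B_{5\delta(y)}|}.
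\end{equation}
The same computation with $\R^n$ in place of $\{w>k\}$ shows that $\EE(\phi_\e)\le C\EE(\phi)$. We record three properties of $\omega$.
\begin{itemize}
\item[(a)] For $y\in K'$ we have $\omega(y)\le C(N/k)^\gamma$. Indeed $5\delta(y)>\dist(y,F)$, so the essential infimum of $w$ on $B_{5\delta(y)}(y)$ is at most $N$. Now use \eqref{om}, Chebyshev's inequality and \eqref{wh}.
\item[(b)] For a.e.\ $y\in\{w\le N\}$ we have $\omega(y)\to0$ as $\e\to0$. Indeed $\delta(y)=\e$ at such points, and we apply the Lebesgue density theorem in \eqref{om}.
\item[(c)] $\int_{\R^n}\omega\,dy=|\{w>k\}|\le Ck^{-\gamma}$, by \eqref{en}.
\end{itemize}
Define $\sigma(N)>0$ by
\[
\sigma(N)^p:=N^{p-1}\Big(\int_{\{w>N\}}g_\phi^p\,dx+N^{-\gamma}\Big).
\]
Then $\sigma(N)\to0$, by \eqref{small} and $\gamma>p-1$. We use (a) and (b) on $K'$, and (c) outside $K'$. This gives
\begin{align}
\int_{\{w>k\}}g_{\phi_\e}^p\,dx&\le C(N/k)^\gamma,\label{d1}\\
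\limsup_{\e\to0}\int_{\{w>k\}}g_{\phi_\e}^p\,dx&\le C(N/k)^\gamma N^{1-p}\sigma(N)^p.\label{d2}
\end{align}

\emph{Step 4: conclusion.} We have $\int\phi_\e\,d\mu\le\int\phi_\e\,d\mu'$. So \eqref{dy}, applied to $u$ and to $v$, gives
\[
\langle\LL T_Nu-\LL T_Nv,\phi_\e\rangle\le C\sum_{i=0}^\infty(2^iN)^{1/p'}\|g_{\phi_\e}\|_{L^p(\{w>2^iN\})}.
\]
As $\e\to0$, the functions $\phi_\e$ converge a.e., hence weakly in $\X$, to a function $\phi_0$ which equals $\phi$ a.e.\ in $F$. By \eqref{d1} the series is dominated by a convergent series independent of $\e$. Thus \eqref{d2} yields
\begin{equation}\label{c1}
\langle\LL T_Nu-\LL T_Nv,\phi_0\rangle\le C\sigma(N)\sum_{i=0}^\infty2^{i(p-1-\gamma)/p}\le C\sigma(N).
\end{equation}
Next, $D\phi_0=D\phi$ a.e.\ on $\{\hat w\le N\}$. By \eqref{hat}, \eqref{d2} with $k=N$, and weak lower semicontinuity,
\[
\int_{\{\hat w>N\}}|D\phi_0|^p\,d\nu\le CN^{1-p}\sigma(N)^p.
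\]
The same bound holds for $\phi$. Hence $\EE(\phi-\phi_0)\le CN^{1-p}\sigma(N)^p$, and \eqref{en} gives
\[
|\langle\LL T_Nu-\LL T_Nv,\phi-\phi_0\rangle|\le C\sigma(N).
\]
Together with \eqref{c1}, this completes the proof.
\end{proof}

\section{Comparison and uniqueness}\label{S4}

Fix $\eta>0$ and define
\[
V:=v+\eta,\qquad\rho:=\frac uV,\qquad\phi:=(\min\{\rho,2\}-1)_+,\qquad\psi:=\frac{(1+\phi)^p-1}p.
\]
Then $0\le\phi\le1$, $\psi\ge\phi$ and $|D\psi|\le2^{p-1}|D\phi|$. On $Z$ we set
\[
P:=J(Du)\cdot D\phi-J(Dv)\cdot D\psi,\qquad m:=|Du|+|Dv|.
\]
The next lemma is our version of the Picone inequality. It is pointwise and does not use the equations.

\begin{lemma}\label{pw}
Almost everywhere on $Z$ we have $P\ge0$ and $\hat w|D\phi|\le18m$. Moreover, for every $\lambda>0$ there is $C_\lambda$ such that, where $\hat w>0$,
\begin{equation}\label{dich}
\hat w^{p-1}|D\phi|^p\le\lambda^p\,\frac{m^p}{\hat w}+C_\lambda P.
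\end{equation}
\end{lemma}

\begin{proof}
Where $D\phi=0$ we also have $P=0$, so we assume $D\phi\neq0$. Inequality \eqref{dich} is clear where $\hat w|D\phi|\le\lambda m$.

Consider first the component $\R^n$ of $Z$. We may assume $1<\rho<2$, so that $w\le3V$. With $\xi:=\nabla u$ and $\xi':=\rho\nabla v$ we have
\[
\nabla\phi=\frac{\xi-\xi'}V,\qquad P=\frac{(J\xi-J\xi')\cdot(\xi-\xi')}V\ge0.
\]
Thus $w|\nabla\phi|\le3|\xi-\xi'|\le6m$. If $w|\nabla\phi|>\lambda m$, then $|\xi-\xi'|\ge\frac\lambda6(|\xi|+|\xi'|)$. In this case \eqref{mon} bounds $P$ from below by a multiple of $V^{p-1}|\nabla\phi|^p$, and \eqref{dich} follows.

Now consider a pair $(x,y)$. By symmetry we may assume $\rho(x)>\rho(y)$. Let $[t_1,t_2]:=[\rho(y),\rho(x)]\cap[1,2]$. Then $D\phi=t_2-t_1$ and $D\psi=\int_{t_1}^{t_2}t^{p-1}dt$, so that
\[
P=\int_{t_1}^{t_2}\big(J(Du)-J(tDv)\big)\,dt.
\]
For $t\in[t_1,t_2]$,
\[
Du-tDv=V(x)(\rho(x)-t)+V(y)(t-\rho(y))\ge0,
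\]
which proves $P\ge0$. Let $t$ lie in the middle third of $[t_1,t_2]$. Since $w\le(\rho+1)V$, and
\[
\frac{\rho(x)-t}{\rho(x)+1}\ge\frac{t_2-t}{t_2+1}\ge\frac{|D\phi|}9,\qquad
\frac{t-\rho(y)}{\rho(y)+1}\ge\frac{t-t_1}3\ge\frac{|D\phi|}9,
\]
we obtain $Du-tDv\ge\hat w|D\phi|/9$. In particular $\hat w|D\phi|\le18m$. If $\hat w|D\phi|>\lambda m$, then \eqref{mon} bounds $J(Du)-J(tDv)$ from below by a multiple of $(\hat w|D\phi|)^{p-1}$. Integrating over the middle third gives \eqref{dich}.
\end{proof}

\begin{theorem}\label{comp}
If $u$ and $v$ solve \eqref{P} with data $0\le\mu\le\mu'$, then $u\le v$ a.e.
\end{theorem}

\begin{proof}
By \eqref{en},
\begin{equation}\label{band}
\int_{\{\hat w\le t\}}m^p\,d\nu\le Ct\qquad(t>0).
\end{equation}
Let $w_k,m_k,\phi_k,\psi_k,P_k$ be defined as above with $T_ku,T_kv$ in place of $u,v$. Then $\phi_k,\psi_k\in\X$. Lemma \ref{pw} and \eqref{band} hold for these functions too, with constants independent of $k$.

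\smallskip
\emph{Step 1: $\phi,\psi\in\X$ and $P\in L^1(\nu)$.} We have $|D\phi_k|\le C_\eta m_k$ and $\hat w_k|D\phi_k|\le18m_k$. We use the first bound on $\{\hat w_k\le1\}$ and the second on each set $\{2^i<\hat w_k\le2^{i+1}\}$, $i\geq0$. By \eqref{band},
\[
\EE(\phi_k)\le C_\eta+C\sum_{i=0}^\infty2^{i(1-p)}.
\]
Since $\phi_k\to\phi$ a.e., it follows that $\phi\in\X$, and so $\psi\in\X$. Moreover $P_k\ge0$, and $P_k=P$ a.e.\ on $\{\hat w\le k\}$. Since $T_kv$ is a supersolution, \eqref{mass} gives
\[
\int_{\{\hat w\le k\}}P\,d\nu\le\int_ZP_k\,d\nu=\langle\LL T_ku,\phi_k\rangle-\langle\LL T_kv,\psi_k\rangle\le\mu(\Omega).
\]
Hence $P\in L^1(\nu)$.

\smallskip
\emph{Step 2: $\phi$ satisfies \eqref{small}.} By \eqref{dich} and \eqref{band}, for $k\ge N$,
\[
\int_{\{k<\hat w\le2k\}}|D\phi|^p\,d\nu\le k^{1-p}\Big(C\lambda^p+C_\lambda\int_{\{\hat w>N\}}P\,d\nu\Big).
\]
We sum over $k=2^iN$, let $N\to\infty$ using Step 1, and then let $\lambda\to0$. This gives
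\begin{equation}\label{osm}
\lim_{N\to\infty}N^{p-1}\int_{\{\hat w>N\}}|D\phi|^p\,d\nu=0,
\end{equation}
which implies \eqref{small} by \eqref{hat}.

\smallskip
\emph{Step 3: $P=0$.} We split the integrals over $Z$ into $\{\hat w\le N\}$ and $\{\hat w>N\}$. On the second set we use H\"older's inequality, \eqref{en} and \eqref{osm}. Thus
\[
\langle\LL T_Nu,\phi\rangle-\langle\LL T_Nv,\psi\rangle=\int_{\{\hat w\le N\}}P\,d\nu+o(1)\qquad\text{as }N\to\infty.
\]
Since $\psi\ge\phi$, the left-hand side is at most $\langle\LL T_Nu-\LL T_Nv,\phi\rangle$. Proposition \ref{key} now gives $\int_ZP\,d\nu\le0$, that is, $P=0$ a.e.

Letting $\lambda\to0$ in \eqref{dich}, we find $D\phi=0$ a.e.\ on $\{\hat w>0\}$. The same is clearly true on $\{\hat w=0\}$. So $\phi=0$ by \eqref{sob}, which means $u\le v+\eta$. As $\eta>0$ is arbitrary, the theorem is proved.
\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
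Every finite measure $\mu\ge0$ is a narrow limit of nonnegative functions in $C_c^\infty(\Omega)$. So existence follows from Remark \ref{rem}(2) and Proposition \ref{stab}. Uniqueness and (1) follow from Theorem \ref{comp}. Assertion (2) follows from Proposition \ref{stab} and uniqueness.
\end{proof}

\section{Signed measures}\label{S5}

In this section $\LL=-\Delta_p$ and $1<p\le n$. Write $\mu=\mu_0+\mu_s^+-\mu_s^-$, where $\mu_0$ vanishes on sets of zero $p$-capacity and $\mu_s^\pm\geq0$ are the positive and negative parts of the component concentrated on such a set. We use quasi-continuous representatives, and ``q.e.'' means up to a set of zero capacity.

We recall from \cite[Sections 2 and 3]{DMOP} that a renormalized solution $u$ exists for every $\mu$, and that every renormalized solution has the following properties. It is finite q.e., and $T_ku\in W_0^{1,p}(\Omega)$ for all $k>0$. There are measures $\lambda_k^\pm\ge0$, concentrated on $\{u=\pm k\}$ and vanishing on sets of zero capacity, such that $\lambda_k^\pm\to\mu_s^\pm$ narrowly and
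\begin{equation}\label{ren}
\int_\Omega J(\nabla T_ku)\cdot\nabla\varphi\,dx=\int_{\{|u|<k\}}\varphi\,d\mu_0+\int_\Omega\varphi\,d\lambda_k^+-\int_\Omega\varphi\,d\lambda_k^-
\end{equation}
for all $\varphi\in W_0^{1,p}(\Omega)\cap L^\infty(\Omega)$.

If $\mu\ge0$, the choice $\varphi=-T_1(u^-)$ gives $\|\nabla T_1(u^-)\|_p^p\le\lambda_k^-(\Omega)\to0$. So $u\ge0$, and \eqref{ren} shows that $u$ satisfies Definition \ref{def}. Hence, for $\mu\ge0$, the renormalized solution is $\SS(\mu)$.

\begin{proof}[Proof of Theorem \ref{B}]
Let $u$ be a renormalized solution, and let $U:=\SS(\mu^+)$.

\smallskip
\emph{Step 1: $u\le U$.} Let $\sigma_k:=\mu_0^++\lambda_k^+$ and $U_k:=\SS(\sigma_k)$. The function $\varphi:=(T_ku-T_kU_k)_+$ vanishes q.e.\ on $\{U_k\ge k\}$. By \eqref{ren} for $u$ and for $U_k$,
\[
\int_\Omega J(\nabla T_ku)\cdot\nabla\varphi\,dx\le\int_\Omega\varphi\,d\sigma_k=\int_\Omega J(\nabla T_kU_k)\cdot\nabla\varphi\,dx.
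\]
Hence $\varphi=0$ and $T_ku\le U_k$. Since $\sigma_k\to\mu^+$ narrowly, Theorem \ref{A}(2) gives $u\le U$ a.e., and therefore q.e.

\smallskip
\emph{Step 2: $\|\nabla T_ku^+-\nabla T_kU\|_p^p=o(k)$ as $k\to\infty$.} Let $M:=\mu_s^+(\Omega)$. We test \eqref{ren} for $u$ with $T_ku^+$, and \eqref{ren} for $U$ with $T_kU$. By dominated convergence,
\[
\|\nabla T_ku^+\|_p^p=kM+o(k),\qquad\|\nabla T_kU\|_p^p=kM+o(k).
\]
Next we test \eqref{ren} for $u$ with $T_1(u^+)\,T_kU$, which equals $k$ q.e.\ on $\{u=k\}$ by Step 1. For $k>1$ we get
\begin{align*}
\int_\Omega T_1(u^+)\,J(\nabla T_ku)\cdot\nabla T_kU\,dx
={}&k\lambda_k^+(\Omega)+\int_{\{|u|<k\}}T_1(u^+)\,T_kU\,d\mu_0\\
&-\int_{\{0<u<1\}}|\nabla u|^p\,T_kU\,dx.
\end{align*}
The last two integrals are $o(k)$, since $T_kU/k\to0$ q.e.\ and boundedly. Replacing $T_1(u^+)$ by $\mathbf 1_{\{u>0\}}$ changes the left-hand side by $O(k^{1/p})$. So the vector fields $A_k:=k^{-1/p}\nabla T_ku^+$ and $B_k:=k^{-1/p}\nabla T_kU$ satisfy
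\[
\|A_k\|_p^p\to M,\qquad\|B_k\|_p^p\to M,\qquad\int_\Omega J(A_k)\cdot B_k\,dx\to M.
\]
If $M>0$, H\"older's inequality gives $\liminf\|A_k+B_k\|_p\ge2M^{1/p}$, and then $A_k-B_k\to0$ by uniform convexity of $L^p$. If $M=0$ the same conclusion is trivial.

\smallskip
\emph{Step 3: conclusion.} Let $v$ be a second renormalized solution. The function $U$ depends only on $\mu$. So Step 2, applied to $u,v$ and to $-u,-v$, gives $\|\nabla T_ku-\nabla T_kv\|_p^p=o(k)$. The map $J:L^p\to L^{p'}$ is homogeneous and uniformly continuous on bounded sets. Hence
\[
\|J(\nabla T_ku)-J(\nabla T_kv)\|_{p'}=o(k^{1/p'}).
\]
Let
\[
\theta_k:=\Big(1-\frac{|T_ku|+|T_kv|}k\Big)_+,\qquad\varphi_k:=\theta_k\,T_1(T_ku-T_kv).
\]
Then $\|\nabla\theta_k\|_p=O(k^{-1/p'})$ and $\theta_k\to1$ a.e. Since $\varphi_k$ vanishes where $|u|\ge k$ or $|v|\ge k$, the right-hand side of \eqref{ren} equals $\int\varphi_k\,d\mu_0$ for both $u$ and $v$. Subtracting the two identities,
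\begin{align*}
&\int_{\{|u-v|<1\}}\theta_k\,\big(J(\nabla u)-J(\nabla v)\big)\cdot(\nabla u-\nabla v)\,dx\\
&\qquad\le\|J(\nabla T_ku)-J(\nabla T_kv)\|_{p'}\,\|\nabla\theta_k\|_p\to0.
\end{align*}
By Fatou's lemma, $\nabla u=\nabla v$ a.e.\ on $\{|u-v|<1\}$. Thus $|\nabla\varphi_k|\le|\nabla\theta_k|$, and $\varphi_k\to0$ in $L^p$ by the Poincar\'e inequality. Since $\varphi_k\to T_1(u-v)$ a.e., we conclude that $u=v$.
\end{proof}

\section{The sublinear problem}\label{S6}

We return to the general operator $\LL$. By Theorem \ref{A}(2), we may approximate all data by bounded functions. Given $\mu\le\mu'$, we always choose bounded functions $0\le\mu_j\le\mu_j'$ converging narrowly to $\mu$ and $\mu'$; this is done by approximating $\mu$ and $\mu'-\mu$. We pass to a.e.\ convergent subsequences without further mention.

The Brezis--Oswald test functions grow like $u$, and $f(\cdot,u)u$ need not be integrable. The next lemma shows that it is integrable on the set that matters.

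\begin{lemma}\label{tail}
Let $u=\SS(\mu+h)$ and $v=\SS(\mu')$, where $0\le\mu\le\mu'$ and $h\in L^1(\Omega)$ satisfies $0\le h\le\Lambda(1+u^{p-1})$. Then, for all $\tau>1$ and $q\in(0,\infty)$,
\[
\int_{\{u>\tau v\}}u^q\,dx\le C,
\]
where $C$ depends only on $\LL,\Omega,\tau,q,\Lambda$ and an upper bound for $(\mu+h)(\Omega)$.
\end{lemma}

\begin{proof}
Fix $1<\tau_1<\tau_2<\tau_3$ and $k>0$. Let $A:=2\tau_3/(\tau_3-\tau_2)$, $L:=2A+1$, and
\[
z_i:=u-\tau_iv\quad(i=1,2),\qquad\chi:=\big(\min\{z_2-k,\,Lk-u\}\big)_+.
\]
We claim that, for every $0\le h\in L^1(\Omega)$,
\begin{equation}\label{chi}
\|\chi\|_{L^{\kappa p}}^p\le Ck\int_{\{z_1\ge k\}}h\,dx,
\end{equation}
with $C$ independent of $k$ and of the data. By approximation and Fatou's lemma we may assume that the data are bounded, so that $u,v\in\X$.

Let $\phi_i:=\min\{(z_i-k)_+,Lk\}$ and $Q_i:=(J(Du)-J(\tau_iDv))\cdot D\phi_i\ge0$. Since $\mu\le\tau_i^{p-1}\mu'$ and $z_2\le z_1$, the equations give
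\[
\int_ZQ_i\,d\nu\le\int_\Omega h\phi_i\,dx\le Lk\int_{\{z_1\ge k\}}h\,dx.
\]
By \eqref{sob}, it is enough to show that $|D\chi|^p\le C(Q_1+Q_2)$. Put $m:=|Du|+|Dv|$, so that $|D\chi|\le Cm$. Since $\tau_1\neq\tau_2$, at each point of $Z$ there is $i\in\{1,2\}$ with $|Dz_i|\ge m/C$. For this $i$ we use \eqref{mon}.

On the component $\R^n$, we have $\nabla\phi_i=\nabla z_i$ a.e.\ where $\chi>0$. Hence $Q_i\ge m^p/C$ there. On a pair with $\chi(x)>\chi(y)$, we have
\[
k+\chi(x)\le z_i(x)\le Lk-\chi(x).
\]
Hence $|D\phi_i|\ge\min\{|Dz_i|,\chi(x)\}\ge|D\chi|/C$, and $Q_i\ge m^{p-1}|D\chi|/C$. The case $\chi(x)<\chi(y)$ is symmetric. This proves \eqref{chi}.

Now suppose that, for some $q>p-1$,
\[
|\{u>\tau_1v,\ u\ge k\}|\le Ck^{-q}\qquad(k\ge1).
\]
By the growth of $h$, the integral in \eqref{chi} is then at most $Ck^{p-1-q}$. On the other hand, $\chi\ge k$ on $\{u>\tau_3v,\ Ak\le u\le2Ak\}$. So this set has measure at most $Ck^{-\kappa q}$. Summing over dyadic levels,
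\[
|\{u>\tau_3v,\ u\ge k\}|\le Ck^{-\kappa q}\qquad(k\ge1).
\]
By \eqref{en} we can start from $q=\kappa(p-1)$. Finitely many such steps, with parameters $\tau_i$ increasing in $(1,\tau)$, reach any prescribed exponent.
\end{proof}

\begin{proof}[Proof of Theorem \ref{C}]
(1) Let $h:=f(\cdot,u)$, $h':=f(\cdot,v)$, and fix $\tau>1$. By Theorem \ref{WH}, $v>0$ a.e.\ in $\Omega$. For $a\ge0$ and $b>0$ let
\[
H_1(a,b):=\frac{(a^p-b^p)_+}{\max\{a,b\}^{p-1}},\qquad H_2(a,b):=\frac{(a^p-b^p)_+}{b^{p-1}}.
\]
Then $H_1\le H_2$ and $H_1(a,b)\le a\mathbf 1_{\{a>b\}}$. Fix $M\ge1$ and consider the bounded weak solutions
\[
u_j:=\SS(\mu_j+T_Mh),\qquad v_j:=\SS(\mu_j'+T_jh').
\]
Put $z:=\tau v_j+1/M$, $\bar u:=\max\{u_j,z\}$ and $\phi_i:=H_i(u_j,z)\in\X$. Then
\[
\phi_1=\bar u-z^p/\bar u^{p-1},\qquad\phi_2=\bar u^p/z^{p-1}-z.
\]
Since $\bar u\ge u_j$, with equality where $\phi_1>0$, two applications of \eqref{pic} give
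\[
J(Du_j)\cdot D\phi_1\ge J(D\bar u)\cdot D\phi_1\ge|D\bar u|^p-|Dz|^p\ge J(Dz)\cdot D\phi_2.
\]
We integrate and use $Dz=\tau Dv_j$ and $\mu_j\phi_1\le\tau^{p-1}\mu_j'\phi_2$. This leaves
\[
\int_\Omega T_Mh\;H_1(u_j,\tau v_j+1/M)\,dx\ge\tau^{p-1}\int_\Omega T_jh'\;H_2(u_j,\tau v_j+1/M)\,dx.
\]
By Lemma \ref{tail}, the integrand on the left is bounded in $L^2$, uniformly in $j$. Letting $j\to\infty$, we get
\[
\int_\Omega T_Mh\;H_1(u_M^*,\tau v+1/M)\,dx\ge\tau^{p-1}\int_\Omega h'\,H_2(u_M^*,\tau v+1/M)\,dx,
\]
where $u_M^*:=\SS(\mu+T_Mh)$. By Theorem \ref{A}, $u_M^*\le u$ and $u_M^*\to u$ a.e.\ as $M\to\infty$. The integrand on the left is now dominated by $hu\mathbf 1_{\{u>\tau v\}}$, which is integrable by Lemma \ref{tail} and (f2). Dominated convergence and Fatou's lemma give
\[
\int_{\{u>\tau v\}}\frac{f(x,v)}{v^{p-1}}(u^p-\tau^pv^p)\,dx\le\int_{\{u>\tau v\}}\frac{f(x,u)}{u^{p-1}}(u^p-\tau^pv^p)\,dx<\infty.
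\]
By (f3), the set $\{u>\tau v\}$ is null. We conclude by letting $\tau\downarrow1$.

\smallskip
(2) Suppose that $u$ is a solution. Since $\mu\ne0$, we have $u>0$ a.e.\ in $\Omega$. As $0\le a_\infty\le\Lambda$, the infimum $\lambda_1(\LL-a_\infty)$ is attained at some $\varphi\ge0$. Let $h:=f(\cdot,u)$ and $u_j:=\SS(\mu_j+T_jh)$. We test the equation for $u_j$ with $(T_j\varphi)^p/(u_j+1/j)^{p-1}$ and use \eqref{pic}. Fatou's lemma and (f3) then give
\[
\EE(\varphi)\ge\int_\Omega\frac{f(x,u)}{u^{p-1}}\,\varphi^p\,dx>\int_\Omega a_\infty\varphi^p\,dx.
\]
Hence $\lambda_1(\LL-a_\infty)>0$.

Conversely, assume $\lambda_1(\LL-a_\infty)>0$. By Theorem \ref{A}, Proposition \ref{stab} and (f2), the map
\[
\mathcal T(h):=f\big(\cdot,\SS(\mu+|h|)\big)
\]
is continuous and compact on $L^1(\Omega)$. A fixed point $h$ gives the solution $\SS(\mu+h)$. By Schaefer's theorem, it suffices to bound the solutions of $h=\theta\mathcal T(h)$ with $\theta\in[0,1]$.

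Suppose that $h_j=\theta_j\mathcal T(h_j)$, with $\theta_j\to\theta$ and $M_j:=\|h_j\|_{L^1}\to\infty$. By homogeneity,
\[
W_j:=M_j^{-1/(p-1)}\SS(\mu+h_j)=\SS\big((\mu+h_j)/M_j\big).
\]
By Proposition \ref{stab}, $W_j\to W$ a.e.\ and $W_j^{p-1}\to W^{p-1}$ in $L^1(\Omega)$. By (f2) and the definition of $a_\infty$, it follows that $h_j/M_j\to\theta a_\infty W^{p-1}$ a.e.\ and in $L^1(\Omega)$. Therefore $W\not\equiv0$ and $W=\SS(\theta a_\infty W^{p-1})$.

Lemma \ref{tail}, with both measures equal to zero, gives $W\in L^p(\Omega)$. So the datum $\theta a_\infty W^{p-1}$ lies in $L^{p'}(\Omega)$. By Remark \ref{rem}(2) and uniqueness, $W$ is the weak solution in $\X$ with this datum. Testing with $W$ gives $\EE(W)\le\int_\Omega a_\infty W^p\,dx$, which contradicts $\lambda_1(\LL-a_\infty)>0$.
\end{proof}

\end{document}
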